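\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sh}{\mathbb S}
\newcommand{\Dw}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{On the Collapsing Configurations of Viscous Radiation Gaseous Stars: Stability without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Navier--Stokes--Poisson system with pressure $\rho^{4/3}$, a physical vacuum boundary, no bulk viscosity, and shear viscosity $\mu\rho^{5/6}$, where $\mu>0$ is arbitrary. This is the viscosity of an ionized gas in Eddington's stellar model, and the only power law that respects the scaling of the problem. Without any symmetry assumption, we determine the fate of every small smooth perturbation of the Lane--Emden star with zero angular momentum. Every such perturbation with negative energy collapses to a point at a finite time $T$, at the rate $(T-t)^{2/3}$, and its rescaled density converges to the Goldreich--Weber profile of the same mass. This collapse is stable. Below the critical mass, every such perturbation expands linearly for all time.
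\end{abstract}

\noindent{\bf MSC class:} 35B35, 35B44, 35Q35, 35Q85, 35R35

\tableofcontents

\section{Introduction}

We consider a self-gravitating viscous gas with the pressure $\rho^{4/3}$ of a radiation star. Its density $\rho$ and velocity $u$ satisfy
\begin{equation}\label{NSP}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0 & \text{in }\Omega(t),\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^{4/3}+\rho\nabla\Psi=\dv\bigl(\mu\rho^{5/6}\,\Sh(\nabla u)\bigr)&\text{in }\Omega(t),\\
\Psi=\Delta^{-1}\rho:=-\frac1{4\pi|x|}*\rho&\text{in }\mathbb R^3 .
\end{cases}
\end{equation}
Here $\Omega(t)=\{\rho>0\}$, $\mu>0$ is a constant, and
\[
\Sh(U)=U+U^\top-\tfrac23(\operatorname{tr}U)\,\mathbb I .
\]
The boundary $\partial\Omega(t)$ moves with the gas, and the density and the normal stress vanish on it. Mass, momentum and angular momentum are conserved. The energy satisfies
\begin{equation}\label{energy}
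E=\int\Bigl(\tfrac12\rho|u|^2+3\rho^{4/3}+\tfrac12\rho\Psi\Bigr)dx,\qquad
\frac{dE}{dt}=-\frac\mu2\int\rho^{5/6}|\Sh(\nabla u)|^2dx .
\end{equation}

The trace-free tensor $\Sh$ is that of a monatomic gas, as in the work of Liu \cite{Liu} from which we start. Liu takes a constant coefficient. We take the one suggested by kinetic theory. With the Coulomb logarithm frozen, the viscosity of a fully ionized gas is proportional to the power $5/2$ of the temperature \cite{Brag}, and in Eddington's model the temperature is proportional to $\rho^{1/3}$ \cite{Chandra}. The resulting exponent $5/6$ is also the only one for which \eqref{NSP} is invariant under the mass-preserving scaling $(t,x)\mapsto(a^{3/2}t,ax)$.

Goldreich and Weber \cite{GW} found exact solutions in which the whole star shrinks to a point, and proposed them as a description of stellar core collapse; see also \cite{Makino,FuLin}. The same family contains expanding solutions, and their stability has been studied in detail. For the inviscid system we refer to Had\v zi\'c and Jang \cite{HJ} for radial perturbations, and to Had\v zi\'c, Jang and Lam \cite{HJL} for non-radial ones. For radial flows with constant viscosity, Liu \cite{Liu} proved stability of a range of linear expansions and instability of the self-similar expansion. Cao \cite{Cao} treated radial perturbations of linear expansions for the viscosity $\rho^\theta$, $0<\theta\le2/3$. For viscous stars with other adiabatic exponents, see \cite{JT,LXZ}.

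Much less is known about collapse. Collapsing solutions of the Euler--Poisson system were constructed in \cite{GHJ1,GHJ2,GHJS1}. Guo, Had\v zi\'c, Jang and Schrecker \cite{GHJS2} proved that the isothermal Larson--Penston collapse, which concentrates no mass, is stable under radial perturbations. Chen and Lin \cite{CL} recently constructed radial white dwarfs that collapse with a Goldreich--Weber profile, by solving backward from the singular time. These results do not say whether the Goldreich--Weber collapse arises from general data. There is a real obstruction: compression amplifies sound waves, and without viscosity infinitely many linear modes grow relative to the radius of the star (see \cite{CL}).

We prove that for \eqref{NSP} the Goldreich--Weber collapse is an attractor, and we classify the dynamics near equilibrium. We know of no earlier nonlinear stability theorem for this collapse, even in spherical symmetry.

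\subsection{The collapsing and expanding configurations}

Let $B$ be the unit ball and let $w$ be the positive radial solution of
\begin{equation}\label{LE}
4\Delta w+w^3=0\ \text{ in }B,\qquad w=0\ \text{ on }\partial B,
\end{equation}
extended by zero. It is smooth on $\overline B$, with $w'<0$ on $(0,1]$, so $w\simeq1-|y|$. The density $w^3$ is the Lane--Emden equilibrium. Its mass, which is the critical (Chandrasekhar) mass, and its second moment are
\[
M_*=\int w^3dy,\qquad I_*=\int w^3|y|^2dy .
\]
The \emph{homogeneous solutions} are
\begin{equation}\label{GW}
\rho=\alpha^{-3}q(x/\alpha)^3,\qquad u=\frac{\alpha'}{\alpha}x,\qquad
\alpha^2\alpha''=\delta,\qquad 4\Delta q+q^3+3\delta=0\ \text{ in }\{q>0\},
\end{equation}
with $q$ radial and $\delta$ constant. They solve \eqref{NSP} because $\Sh(\mathbb I)=0$.

For small $\delta$, the ordinary differential equation in \eqref{GW} has a solution close to $w$, which we rescale so that $\int q^3|x|^2=I_*$. By Lemma \ref{lm:profile} below, these pairs $(q,\delta)$ are parametrized by their mass $M$ near $M_*$. We denote them by $(w_M,\delta_M)$. The number $\delta_M$ has the sign of $M_*-M$.

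\subsection{Main results}

We describe the initial data by a map $X_0$, a vector field $X_1$ and a function $m$ on $\overline B$:
\[
\Omega(0)=X_0(B),\qquad(\rho_0\circ X_0)\det\nabla X_0=m\,w^3,\qquad u_0\circ X_0=X_1 .
\]
The data are called \emph{$\eps$-admissible} if
\begin{gather}
\|X_0-y\|_{C^{122}}+\|X_1\|_{C^{122}}+\|m-1\|_{C^{122}}<\eps,\label{data1}\\
\int\rho_0\,x\,dx=\int\rho_0u_0\,dx=\int\rho_0\,x\times u_0\,dx=0 .\label{data2}
\end{gather}
The first two conditions in \eqref{data2} only fix a Galilean frame. No symmetry, irrotationality or compatibility condition is imposed, and the mass $M=\int\rho_0$ is not prescribed. Define the radius and the profile of a solution by
\begin{equation}\label{radius}
\alpha(t)=\Bigl(I_*^{-1}\int\rho|x|^2dx\Bigr)^{1/2},\qquad q(t,x)=\alpha(t)\,\rho^{1/3}\bigl(t,\alpha(t)x\bigr).
\end{equation}
Strong solutions are defined in Section \ref{sec:method}.

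\begin{thm}[Dynamics near the Lane--Emden Star]\label{thm1}
For every $\mu>0$ there is $\eps>0$ such that all $\eps$-admissible data generate a unique strong solution of \eqref{NSP} on a maximal interval $[0,T)$. Exactly one of the following occurs as $t\to T$.
\begin{enumerate}
\item[(a)] \emph{Collapse.} $M>M_*$, $T<\infty$, and $\alpha(t)\sim(9|\delta_M|/2)^{1/3}(T-t)^{2/3}$.
\item[(b)] \emph{Self-similar expansion.} $M>M_*$, $T=\infty$, and $\alpha(t)\sim(9|\delta_M|/2)^{1/3}t^{2/3}$.
\item[(c)] \emph{Linear expansion.} $T=\infty$, and the flow map divided by $t$ converges in $W^{1,\infty}(B)$ to a bi-Lipschitz map.
\item[(d)] \emph{Critical behavior.} $M=M_*$ and, for some $c>0$, either $T=\infty$ and $\alpha(t)\to c$, or $T<\infty$ and $\alpha(t)\sim c\,(T-t)$.
\end{enumerate}
In cases (a), (b) and (d), $q(t)\to w_M$ uniformly on $\mathbb R^3$, and $\alpha^{-1}\partial\Omega(t)$ converges to the sphere $\partial\{w_M>0\}$ in Hausdorff distance. In case (a) the whole mass concentrates at the origin, and
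\[
\|q(t)-w_M\|_{L^\infty}=O\bigl(|\log(T-t)|^{-1/4}\bigr),\qquad
\alpha\int\rho\Bigl|u-\frac{\alpha'}\alpha x\Bigr|^2dx=O\bigl(|\log(T-t)|^{-10/3}\bigr).
\]
\end{thm}

\begin{thm}[Criteria for Collapse and Expansion]\label{thm2}
In Theorem \ref{thm1}, case (a) occurs if $E(0)<0$, and also if $E(0)=0$ and $\Sh(\nabla u_0)\not\equiv0$. Case (c) occurs if $M<M_*$.
\end{thm}

\begin{thm}[Stability of the Goldreich--Weber Collapse]\label{thm3}
The data leading to (a) form an open subset of the $\eps$-admissible data, in the norm \eqref{data1}. So do the data leading to (c).
\end{thm}

For example, $m$ a constant slightly above $1$, $X_0=y$ and $X_1=0$ give $E(0)<0$. So a slightly overloaded star released from rest collapses as in (a), and so do all admissible data close to it. Also, a collapsing homogeneous solution with small $\delta<0$, of any energy, satisfies $\alpha^{1/2}\alpha'\to-\sqrt{2|\delta|}$. After rescaling it is therefore admissible at all late times, and Theorem \ref{thm3} gives its asymptotic stability.

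\begin{rmk}
The condition on the angular momentum $\ell$ is necessary for (a). As long as $q$ is bounded, $E\ge|\ell|^2/(2I_*\alpha^2)-C/\alpha$, so $\alpha$ cannot tend to zero if $\ell\ne0$. We make no claim about other viscosity laws, including the constant one, or about masses far from $M_*$. The number $122$ and the exponent $1/4$ have not been optimized.
\end{rmk}

\section{Lagrangian Formulations}

Let $X(t,y)$, $y\in B$, be the flow map, with $X(0)=X_0$. Put $\bar\rho=mw^3$, so that $\rho\circ X=\bar\rho/\det\nabla X$. For any positive function $\alpha(t)$, set
\[
X=\alpha\eta,\qquad ds=\alpha^{-3/2}dt,\qquad v=\eta_s,\qquad H=\alpha_s/\alpha .
\]
Thus $X_t=\alpha^{-1/2}(v+H\eta)$. With $F=\nabla\eta$ and $J=\det F$, define
\begin{gather*}
Q=m^{4/3}J^{-1/3}F^{-\top},\qquad
\Sigma=\mu\,m^{5/6}J^{1/6}\,\Sh(\nabla v\,F^{-1})F^{-\top},\\
\psi(y)=-\frac1{4\pi}\int\frac{\bar\rho(y')\,dy'}{|\eta(y)-\eta(y')|},\qquad g=F^{-\top}\nabla\psi .
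\end{gather*}
Then \eqref{NSP} becomes
\begin{equation}\label{lag}
\bar\rho\Bigl(v_s+\tfrac12Hv+\bigl(H_s-\tfrac12H^2\bigr)\eta\Bigr)+\dv(w^4Q)+\bar\rho g=\dv(w^{5/2}\Sigma).
\end{equation}
We write $\bar\psi,\bar g$ for $\psi,g$ at $\eta=y$, $m=1$. By \eqref{LE}, $4w+\bar\psi$ is constant on $B$. We shall use the abbreviations
\begin{equation}\label{Aff}
Av=-\mu\dv\bigl(w^{5/2}\Sh(\nabla v)\bigr),\quad
\mathfrak f=m^{-1}\dv(w^{5/2}\Sigma)+Av,\quad
f=-\bar\rho^{-1}\dv(w^4Q)-g .
\end{equation}

\subsection{The collapsing star in the perturbation variables}\label{sec:variables}

Now let $\alpha$ be given by \eqref{radius}. The time $s$ is that of \cite{HJ,Liu}. The normalization by the moment of inertia is the one McGehee \cite{McG} used for total collisions of point masses. The conservation laws and \eqref{data2} give
\begin{equation}\label{constraints}
\int\bar\rho|\eta|^2=I_*,\qquad\int\bar\rho\,\eta=\int\bar\rho\,v=\int\bar\rho\,\eta\times v=0,\qquad\int\bar\rho\,\eta\cdot v=0 .
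\end{equation}
Testing \eqref{lag} with $\eta$, we obtain
\begin{equation}\label{Heq}
H_s=\tfrac12H^2+\delta+\kappa,\qquad E=I_*\alpha^{-1}\bigl(\tfrac12H^2+\tfrac12\kappa+\delta\bigr),
\end{equation}
where
\[
\delta(s)=I_*^{-1}\int\bigl(3\bar\rho^{4/3}J^{-1/3}+\tfrac12\bar\rho\psi\bigr)dy,\qquad
\kappa(s)=I_*^{-1}\int\bar\rho|v|^2dy .
\]
The virial identity for \eqref{LE} says that $\delta=0$ when $\eta=y$ and $m=1$.

Many maps $\eta$ produce the same density, so $\eta-y$ cannot be expected to decay. We measure the distance from the homogeneous solutions by $v$ and by
\[
W=4w\,m^{1/3}J^{-1/3}+\psi+\tfrac12\delta|\eta|^2-c(s),\qquad\text{with $c(s)$ chosen so that }\int w^2W=0 .
\]
By the Piola identity,
\begin{equation}\label{force}
\bar\rho F^{-\top}\nabla W=\dv(w^4Q)+\bar\rho(g+\delta\eta).
\end{equation}
Hence \eqref{lag} reads
\begin{equation}\label{mom}
\bar\rho\bigl(v_s+\tfrac12Hv+\kappa\eta\bigr)+\bar\rho F^{-\top}\nabla W=\dv(w^{5/2}\Sigma).
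\end{equation}
Testing \eqref{force} with constant vectors, with $\eta$ and with $v$ gives
\begin{equation}\label{Wconstraints}
\int\bar\rho F^{-\top}\nabla W=0,\qquad\int\bar\rho\,\eta\cdot F^{-\top}\nabla W=0,\qquad
I_*\delta_s=\int\bar\rho\,v\cdot F^{-\top}\nabla W .
\end{equation}

Introduce the operators
\[
\Dw v=w^{-2}\dv(w^3v),\qquad L\phi=\tfrac43\phi+\Delta^{-1}(w^2\phi).
\]
A prime on $\psi$ or $g$ denotes the derivative with respect to $\eta$. In particular $\bar\psi'v=-4\nabla w\cdot v-\Delta^{-1}\dv(w^3v)$. The perturbation variables satisfy
\begin{equation}\label{system}
\begin{cases}
w^3v_s+Av+w^3\nabla W=R_1,\\
W_s+L\Dw v=R_2-c_s,
\end{cases}
\end{equation}
where
\begin{align*}
R_1&=\mathfrak f-w^3(F^{-\top}-\mathbb I)\nabla W-w^3\bigl(\tfrac12Hv+\kappa\eta\bigr),\\
R_2&=-\tfrac43w\bigl(m^{1/3}J^{-1/3}\operatorname{tr}(\nabla vF^{-1})-\dv v\bigr)+(\psi'-\bar\psi')v+\delta\,\eta\cdot v+\tfrac12\delta_s|\eta|^2 .
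\end{align*}

\subsection{Comments and methodology}\label{sec:method}

The term $\frac12Hv$ is the damping exploited in \cite{HJ,Liu}. During collapse it has the wrong sign. A viscosity $\rho^\theta$ would enter \eqref{lag} with the factor $\alpha^{5/2-3\theta}$, so a constant viscosity fades as $\alpha\to0$, while ours persists. Two difficulties remain.

First, the viscosity does not see the ten conformal Killing fields. Seven are controlled by \eqref{constraints}. The other three are damped only through their coupling with $W$, which we capture by correctors in the spirit of \cite{SK}.

Second, the pressure relaxes at the rate $w^{3/2}$, which vanishes at the vacuum. One expects $|\nabla v|\approx w^{3/2}e^{-sw^{3/2}/\mu}$. This is integrable in time along each particle path, but its supremum is of size $1/s$, which is not integrable. We obtain such a bound by integrating the momentum equation inward from the vacuum. This yields an ordinary differential equation in time, as in the radial works \cite{LXZ,Liu}. The rate $1/s$ is exactly enough to bound the highest energy, by Hardy's inequality in time. We then interpolate between a bounded high energy and a decaying low energy, as Guo and Tice \cite{GT} do for surface waves. Conormal derivatives were used for the local theory of a viscous vacuum boundary by Gui, Wang and Wang \cite{GWW}.

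\paragraph{Notation.}
Fix $N=120$. Implicit constants may depend on $\mu$. The letter $Z$ denotes any of the fields $y_i\partial_j-y_j\partial_i$ and $(1-|y|^2)\partial_i$, and $Z^I$ is a product of $|I|$ of them. The function $Zw/w$ is smooth on $\overline B$, and $[Z,\nabla]$ is a smooth matrix times $\nabla$. Set
\[
\|\phi\|_{k,a}^2=\sum_{|I|\le k}\int_Bw^a|Z^I\phi|^2,\qquad
\|\phi\|_{V^k}=\|\nabla\phi\|_{k,5/2}+\|\phi\|_{k,3},\qquad
\langle\phi,\chi\rangle=\int_Bw^2\phi\chi,
\]
and $V=V^0$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|\phi\|_{k,1/2}\lesssim\|\phi\|_{V^k},\qquad
\inf_{c\in\mathbb R}\|\phi-c\|_{0,a}\lesssim\|\nabla\phi\|_{0,a+2}\quad(a>-1).
\end{equation}
By a cut-off argument, $C_c^\infty(B)$ is dense in $V$. So the dual $V_*$ is a space of distributions, and testing with elements of $V$ produces no boundary terms. Put $\|R\|_{V_*^k}=\sum_{|I|\le k}\|Z^IR\|_{V_*}$. From the definitions and \eqref{hardy},
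\begin{equation}\label{dual}
\begin{gathered}
\|\dv(w^{5/2}U_1)+w^{3/2}U_2\|_{V_*^k}\lesssim\|U_1\|_{k,5/2}+\|U_2\|_{k,5/2},\qquad
\|\Dw v\|_{k,1/2}+\|v\|_{k+1,3}\lesssim\|v\|_{V^k},\\
\|w^3b\nabla\phi\|_{V_*}\lesssim\bigl(\|b\|_\infty+\|Zb\|_\infty\bigr)\|\phi\|_{0,7/2},\qquad
|\langle\phi,\chi\rangle|\le\|\phi\|_{0,7/2}\|\chi\|_{0,1/2}.
\end{gathered}
\end{equation}
Let $\tilde Z=w^3Zw^{-3}$. For $|I|=k\ge1$, the Leibniz rule and \eqref{dual} give
\begin{equation}\label{comm}
\begin{gathered}
\|\tilde Z^IAv-AZ^Iv\|_{V_*}+\|[Z^I,\Dw]v\|_{0,1/2}\lesssim\|v\|_{V^{k-1}},\\
\|w^3[Z^I,\nabla]\phi\|_{V_*}\lesssim\|\phi\|_{k-1,7/2}.
\end{gathered}
\end{equation}

For pointwise bounds we use the shells $B^\lambda=\{\lambda/2<1-|y|\le\lambda\}$, $\lambda=1,\frac12,\frac14,\dots$, and the norms
\[
[\phi]_k^2=\lambda^{-1}\sum_{|I|\le k}\int_{B^\lambda}|Z^I\phi|^2,\qquad\text{so that}\qquad
\|\phi\|_{k,a}^2\simeq\sum_\lambda\lambda^{a+1}[\phi]_k^2 .
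\]
The dependence of $[\cdot]_k$ on $\lambda$ is suppressed. For $\lambda\le\frac12$, stretching the normal variable turns $[\cdot]_k$ into the $H^k$ norm on $(\frac12,1)\times S^2$. So the Sobolev, interpolation and Moser inequalities hold uniformly in $\lambda$. In particular, $[\cdot]_k$ is an algebra norm for $k\ge2$, and $[\phi]_3$ bounds $\phi$ and $Z\phi$ on $B^\lambda$. Summing over the shells gives
\begin{equation}\label{moser}
\|Z^I\phi\,Z^{I'}\chi\|_{0,a}\lesssim\|\phi\|_\infty\|\chi\|_{k,a}+\|\chi\|_\infty\|\phi\|_{k,a},\qquad|I|+|I'|\le k .
\end{equation}
Finally, set
\begin{gather*}
\|v\|_Y=\sup_\lambda[\nabla v]_3+\|v\|_{V^9},\qquad G(v)=\|v\|_Y^{2/3}\|v\|_{V^9}^{1/3},\\
e=\|\eta-y\|_Y+\|m-1\|_{C^{122}},\qquad e_k=\|\eta-y\|_{V^k}+\|m-1\|_{C^{122}}.
\end{gather*}
The number $e$ will always be small. We have $[\nabla v]_9\lesssim\lambda^{-7/4}\|v\|_{V^9}$. Interpolation, followed by integration along rays, gives
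\begin{equation}\label{interp}
[\nabla v]_4\lesssim\lambda^{-7/24}\|v\|_Y,\qquad\lambda^{7/12}[\nabla v]_5+[v]_5\lesssim G(v).
\end{equation}
A \emph{coefficient} is an analytic tensor-valued function $b$ of $(F,m,\nabla m)$ near $(\mathbb I,1,0)$. It is \emph{small} if it vanishes at that point. By \eqref{moser} and \eqref{interp}, for $k\le N$,
\begin{equation}\label{coef}
[b\nabla v]_4\lesssim\lambda^{-7/8}G(v),\qquad\text{and}\qquad
[b]_3\lesssim e,\quad\|b\|_{k,5/2}\lesssim e_k\quad\text{if $b$ is small.}
\end{equation}
Note that $\mathfrak f=\dv(w^{5/2}b_1\nabla v)+w^{5/2}b_2\nabla v$ with small coefficients $b_1,b_2$.

A \emph{strong solution} is a curve $X\in C_t(Y\cap V^N)$ of orientation-preserving bi-Lipschitz maps which solves \eqref{lag} and has the following regularity. The quantity $\|X_t\|_Y+\|X_t\|_{V^N}+\|X_{tt}\|_{V^3}$ is locally square integrable in time. Moreover, $X_t$ and $X_{tt}$ are continuous in time for $\|\cdot\|_{N,3}$ and $\|\cdot\|_{3,3}$, respectively. Such a solution is classical inside the star, and its stress tends to zero at the boundary for almost every $t$.

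\paragraph{Four lemmas.}
For $r=|y|\ge\frac12$ let $\nu=y/r$ and $\nabla^\tau=\nabla-\nu\partial_r$. For a matrix field $U$ we then have $\dv U=\partial_r(U\nu)+\dv^\tau U$, where $\dv^\tau$ contains only angular derivatives. Also,
\begin{equation}\label{normal}
\Sh(\nabla v)\nu=\partial_rv+\tfrac13(\nu\cdot\partial_rv)\nu+(\text{terms linear in }\nabla^\tau v).
\end{equation}

\begin{lm}\label{lm:I}
Let $\cI\phi(r\nu)=-w^{-5/2}\int_r^1\phi(r'\nu)\,dr'$. If $\beta>-1$ and $[\phi]_3\le\lambda^\beta$ for all $\lambda\le\frac12$, then $[\cI\phi]_3\lesssim\lambda^{\beta-3/2}$. If in addition $\phi=\partial_r(w^{5/2}U)$ with $\|U\|_{0,5/2}<\infty$, then $U=\cI\phi$.
\end{lm}

\begin{proof}
Angular derivatives commute with the integral, and the shells contribute $\sum_{\lambda'\le\lambda}\lambda'^{1+\beta}\lesssim\lambda^{1+\beta}$. The derivative $(1-r)\partial_r$ turns the integral into $-(1-r)\phi$, which has the same size. For the last claim, $w^{5/2}U$ has a limit at $r=1$. This limit is zero because $w^{-5/2}$ is not integrable.
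\end{proof}

The kernel of $v\mapsto\Sh(\nabla v)$ is $\cK=\cK_0\oplus\cK_1$. Here $\cK_0$ is spanned by the translations, the rotations and the dilation $y$, and
\[
\cK_1=\bigl\{K_a=2(a\cdot y)y-|y|^2a+\tfrac{I_*}{3M_*}a:\ a\in\mathbb R^3\bigr\}.
\]
The two summands are orthogonal in $L^2(w^3)$. Evaluating on $\partial B$ shows that $\Dw K_a\neq0$ for $a\ne0$.

\begin{lm}\label{lm:korn}
(i) If $\Pi_\cK$ is the $L^2(w^3)$ projection onto $\cK$, then $\|v-\Pi_\cK v\|_V\lesssim\|\Sh(\nabla v)\|_{0,5/2}$.

(ii) There is a bounded linear map $\cB:L^2(w^{7/2})\to V$ such that $\cB\phi\perp\cK_1$ in $L^2(w^3)$ and $\dv(w^3\cB\phi)=w^{7/2}(\phi-\bar\phi)$. Here $\bar\phi$ is the mean of $\phi$ for the weight $w^{7/2}$.
\end{lm}

\begin{proof}
L\'opez Garc\'ia \cite{LG} proved that $\inf_{K\in\cK}\|\nabla(v-K)\|\lesssim\|\Sh(\nabla v)\|$ on bounded John domains, in $L^2$ weighted by any nonnegative power of the distance to the boundary. With \eqref{hardy} this gives (i).

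For (ii) we follow \cite{DMRT}. By \eqref{hardy} and the Riesz representation theorem, $w^{7/2}(\phi-\bar\phi)=\dv U$, where $U$ is linear in $\phi$ and $\|U\|_{0,-11/2}\lesssim\|\phi\|_{0,7/2}$. Let $\chi_i$ be a partition of unity subordinate to Whitney balls. Each $\dv(\chi_iU)$ has integral zero, and $\sum_i\|\dv(\chi_iU)\|_{0,-7/2}^2\lesssim\|\phi\|_{0,7/2}^2$. Apply Bogovskii's operator on each ball and sum. We obtain $\Xi$ with
\[
\dv\Xi=\dv U,\qquad\|\nabla\Xi\|_{0,-7/2}+\|\Xi\|_{0,-11/2}\lesssim\|\phi\|_{0,7/2}.
\]
Then $w^{-3}\Xi\in V$. To obtain the orthogonality, add a field $w^{-3}\operatorname{curl}(\chi\,a\times y)$, where $\chi\ge0$ is a radial cut-off. This is possible because its pairing with $K_{a'}$ is $4\int\chi\,(a\times y)\cdot(a'\times y)$, a positive multiple of $a\cdot a'$.
\end{proof}

The next lemma is a form of the classical linear stability of the Lane--Emden star; compare \cite{HJ,HJL}. Let
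\[
\mathcal X=\{\phi\in L^2(w^2):\ \langle\phi,1\rangle=\langle\phi,y_i\rangle=\langle\phi,|y|^2\rangle=0\}.
\]

\begin{lm}\label{lm:L}
$\langle L\phi,\phi\rangle\gtrsim\|\phi\|_{0,2}^2$ on $\mathcal X$. Moreover, $L\Dw y$ is the constant $4w'(1)$.
\end{lm}

\begin{proof}
Since $L-\frac43$ is compact, it suffices to prove strict positivity in each spherical harmonic degree $l$.

In degree $l$, the operator $\frac43-L$ has the positive kernel $(2l+1)^{-1}\min(r,r')^l/\max(r,r')^{l+1}$ with respect to $w^2r^2dr$. We have $L\partial_iw=0$ and $-w'>0$. By the Perron--Frobenius theorem, $\frac43$ is the top eigenvalue for $l=1$, and it is simple. Since $\langle\partial_iw,y_i\rangle\ne0$, this settles $l=1$. For $l\ge2$, comparison of the kernels bounds the norm by $\frac35\cdot\frac43$.

A radial $\phi$ with $\langle\phi,1\rangle=0$ can be written as $\Dw(\chi(r)y)=\zeta\chi'+3\zeta'\chi$, where $\zeta=rw$. By the Cauchy--Schwarz inequality, $\zeta^3\chi^2\to0$ at both endpoints. Use $4\zeta''=-w^2\zeta$ and $\nabla\Delta^{-1}(w^2\phi)=w^3\chi y$, and integrate by parts. The result is
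\[
\langle L\phi,\phi\rangle=\frac{16\pi}3\int_0^1\zeta^4\chi'^2\,dr .
\]
This vanishes only for multiples of $\Dw y$, and $\langle\Dw y,|y|^2\rangle=-2I_*\ne0$. The same two identities give $\nabla L\Dw y=0$, and the constant is read off at $r=1$.
\end{proof}

\begin{lm}\label{lm:grav}
For small $e$ and $0\le k\le N$,
\begin{gather}
\|\psi-\bar\psi\|_{k,1/2}+\|g-\bar g\|_{k,5/2}\lesssim e_k,\qquad
\|\Delta^{-1}\dv(w^3v)\|_{k,1/2}\lesssim\|v\|_{k,3},\label{g1}\\
\|(\psi'-\bar\psi')v\|_{k,1/2}+\|(g'-\bar g')v\|_{k,5/2}\lesssim e\|v\|_{V^k}+e_k\|v\|_Y,\label{g2}\\
\|\bar g'v\|_{k,5/2}\lesssim\|v\|_{V^k},\qquad\|g''(v,\tilde v)\|_{3,5/2}\lesssim\|v\|_Y\|\tilde v\|_Y,\label{g3}\\
\|Z^I(g-\bar g)\|_\infty\lesssim e,\qquad\|Z^I(g'v)\|_\infty\lesssim G(v)\qquad(|I|\le3).\label{g4}
\end{gather}
For $k=0$ the last term in \eqref{g2} can be omitted.
\end{lm}

\begin{proof}
Let $\phi^\flat(y,y')=(\phi(y)-\phi(y'))/|y-y'|$, so that $|\phi^\flat|\le\|\nabla\phi\|_\infty$. As in \cite{HJL}, we differentiate in both variables at once, using $\bZ=Z_y+Z_{y'}$. We have $\bZ\log|y-y'|=y^\flat\cdot(Zy)^\flat$. By induction, all $\bZ$-derivatives of this function are bounded, and
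\[
|\bZ^I\phi^\flat|\lesssim\sum_{|I'|\le|I|}|(Z^{I'}\phi)^\flat| .
\]
For $j=1,2$ let $\mathcal N_j\Theta(y)=\int w(y')^3|y-y'|^{-j}\Theta(y,y')\,dy'$. Changing variables by the flow of $Z$ gives $|Z^I\mathcal N_j\Theta|\lesssim\sum_{|I'|\le|I|}\mathcal N_j|\bZ^{I'}\Theta|$. With Young's inequality, this proves the second bound in \eqref{g1}. Next,
\[
4\pi\psi=-\mathcal N_1\bigl(m(y')|\eta^\flat|^{-1}\bigr),\qquad
4\pi g=\mathcal N_2\bigl(m(y')\eta^\flat|\eta^\flat|^{-3}\bigr).
\]
The integrands are analytic functions of the small quantity $(\eta-y)^\flat$.

On $B\times B$ consider the finite measure
\[
d\mathfrak m=w(y')^3\bigl(w(y)^{1/2}+w(y)^{5/2}|y-y'|^{-2}\bigr)dy\,dy' .
\]
The Cauchy--Schwarz inequality gives $\|\mathcal N_1\Theta\|_{0,1/2}+\|\mathcal N_2\Theta\|_{0,5/2}\lesssim\|\Theta\|_{L^2(\mathfrak m)}$. We also have $\|\phi^\flat\|_{L^2(\mathfrak m)}\lesssim\|\phi\|_V$. For the first part of $\mathfrak m$, this follows from \eqref{hardy} and the integrability of $|y-y'|^{-2}$. For the second part, bound $|\phi^\flat|^2$ by the mean of $|\nabla\phi|^2$ over the segment $[y,y']$, on which $w\gtrsim w(y)w(y')$.

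The flows of the fields $\bZ$ preserve $B\times B$ and have bounded divergence with respect to $\mathfrak m$. The usual proof of the Gagliardo--Nirenberg inequalities by integration by parts therefore applies. So Moser's product and composition estimates hold for $(\bZ,\mathfrak m)$. Applied to the integrands and their derivatives in $\eta$, they give \eqref{g1}--\eqref{g3}.

For \eqref{g4}, note that $|(Z^I\phi)^\flat|\lesssim\|\phi\|_Y$ when $|I|\le1$. When $|I|\le3$, \eqref{interp} and the concavity of $1-|y|$ give $|(Z^I\phi)^\flat|\lesssim w(y')^{-7/12}G(\phi)$. In each term of the Leibniz expansion, we need the second bound for the factor containing $v$ and for at most one other factor. The weight $w(y')^3$ absorbs both losses.
\end{proof}

\section{Local Solutions and Stability of the Linear Expansion}

If $\alpha$ is constant, or is an increasing affine function of $t$, then \eqref{lag} becomes
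\begin{equation}\label{local}
w^3z+Av=\mathfrak f+w^3f,\qquad z:=v_s+\sigma v,\qquad\eta_s=v .
\end{equation}
In the first case $\sigma=0$. In the second case $\sigma=(S-s)^{-1}$ with $S=2/H(0)$, and $s\to S$ corresponds to $t\to\infty$. The next proposition therefore gives both local existence and global stability of the linearly expanding Lane--Emden star.

\begin{prop}\label{prop:local}
Let $1\le S\le S_0$, and let $\sigma=0$ or $\sigma=(S-s)^{-1}$. Let $\eta_0,v_0\in V^N$, and let $z_0$ be the initial value of $z$ determined by \eqref{local}. There is $r_0(S_0)>0$ such that, if
\[
\mathfrak r:=\|\eta_0-y\|_Y+\|v_0\|_Y+\|z_0\|_{3,3}+\|m-1\|_{C^{122}}\le r_0(S_0),
\]
then \eqref{local} has a strong solution on $[0,S)$ with $\int_0^S\|v\|_Y\,ds\le C(S_0)\,\mathfrak r$.
\end{prop}

No smallness in $V^N$ is required. This matters because $\|\eta\|_{V^N}$ may grow during collapse.

\begin{proof}
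Let $\varpi=e^{-\Gamma s}(S-s)^{1/4}$ with $\Gamma\ge1$. Constants may depend on $S_0$, and they depend on $\Gamma$ only where indicated.

\emph{Step 1: the linear equation.} By Lemma \ref{lm:korn}(i) and Lions' theorem, the equation $w^3(\xi_s+\sigma\xi)+A\xi=R+\sigma w^3\tilde R$ is uniquely solvable. Apply $\tilde Z^I$, test with $\varpi^2Z^I\xi$, and use \eqref{comm} inductively. The higher regularity is justified by difference quotients along the flows of the fields $Z$. We get
\begin{equation}\label{linest}
\sup_s\|\varpi\xi\|_{k,3}^2+\int\varpi^2\|\xi\|_{V^k}^2\,ds\lesssim\|\xi(0)\|_{k,3}^2+\int\varpi^2\bigl(\|R\|_{V_*^k}^2+\sigma\|\tilde R\|_{k,3}^2\bigr)ds,
\end{equation}
and $\xi$ is continuous in time for $\|\cdot\|_{k,3}$.

\emph{Step 2: the normal derivative.} We claim that if $\xi\in V^9$ and $A\xi=\dv(w^{5/2}U_1)+w^{3/2}U_2$, then
\begin{equation}\label{elliptic}
\|\xi\|_Y\lesssim\|\xi\|_{V^9}+\|U_1\|_{9,5/2}+\sup_\lambda\bigl([U_1]_3+[U_2]_3\bigr).
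\end{equation}
Normalize the right side to be $1$, and let $U=\mu\Sh(\nabla\xi)+U_1$. Then $[U_1]_4\lesssim\lambda^{-7/24}$, and Lemma \ref{lm:I} gives
\[
U\nu=-\cI\bigl(w^{3/2}U_2+w^{5/2}\dv^\tau U\bigr).
\]
Suppose that $[\nabla\xi]_4\lesssim\lambda^{-\beta}$, with $\beta\le\frac74$ and $\beta\ne1$. Integration along rays gives $[\xi]_4\lesssim1+\lambda^{1-\beta}$. The last display and \eqref{normal} then give $[\nabla\xi]_3\lesssim1+\lambda^{1-\beta}$. We may start with $\beta=\frac74$, which yields $[\nabla\xi]_3\lesssim\lambda^{-3/4}$. Interpolation with $[\nabla\xi]_9\lesssim\lambda^{-7/4}$ then allows $\beta=\frac{11}{12}$, and \eqref{elliptic} follows.

\emph{Step 3: contraction.} Choose $\vartheta\in(0,1]$ with $\vartheta(\|\eta_0-y\|_{V^N}+\|v_0\|_{V^N})\le\mathfrak r$. Put $\|\cdot\|_{Y_\vartheta}=\|\cdot\|_Y+\vartheta\|\cdot\|_{V^N}$. The estimates \eqref{moser} and \eqref{g1}--\eqref{g3} are linear in the highest norm, so the constants below do not depend on $\vartheta$. Consider the set of $v$ with $v(0)=v_0$ and
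\[
\tn v:=\|\varpi v\|_{L^2Y_\vartheta}+\|\varpi z\|_{L^2V^3}\le C_1\mathfrak r .
\]
For large $C_1$ it contains $v_0\exp(-\int_0^s\sigma)$. Given $v$ in this set, put $\eta=\eta_0+\int_0^sv$. For two such elements, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gain}
\sup_se^{-\Gamma s}\bigl(\|\eta_1-\eta_2\|_{Y_\vartheta}+\|v_1-v_2\|_{V^3}\bigr)\lesssim\Gamma^{-1/4}\tn{v_1-v_2}.
\end{equation}
Likewise, $e^{-\Gamma s}(\|\eta-y\|_{Y_\vartheta}+\|v\|_{V^3})\lesssim\mathfrak r+\Gamma^{-1/4}\tn v$.

Let $\tilde v$ solve the linear equation with data $v_0$ and right side $\mathfrak f+w^3f$, computed from $(\eta,v)$. Then $\tilde z=\tilde v_s+\sigma\tilde v$ solves the linear equation with data $z_0$ and
\[
R=(\partial_s+\sigma)\mathfrak f+w^3f_s,\qquad\tilde R=f .
\]
To justify this, solve for $\tilde z$ first, integrate in time, and use uniqueness. We apply \eqref{linest} to $\tilde v$ with $k=9$ and $k=N$, and to $\tilde z$ with $k=3$. We apply \eqref{elliptic} to $\tilde v$ with
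\begin{align*}
U_1&=b_1\nabla v-m^{-1}w^{3/2}(Q-\mathbb I),\\
U_2&=w\,b_2\nabla v+w^{5/2}(Q-\mathbb I)\nabla m^{-1}-w^{3/2}(g-m^{-1}\bar g+\tilde z).
\end{align*}
Here $[w^{3/2}\tilde z]_3\lesssim\|\tilde z\|_{V^3}$, which has already been estimated. The other terms are of two kinds.

The terms coming from $f$ vanish at $\eta=y$, $m=1$. By \eqref{coef} and Lemma \ref{lm:grav}, they are Lipschitz functions of $\eta\in Y_\vartheta$ in each of the required norms. For the norm $\|f\|_{3,3}$, note that $w^{-3}\dv(w^4Q)$ involves only $Q$ and $ZQ$. The linear part of $w^3f_s$ is bounded in $V_*^3$ by $\|v\|_{V^3}$. Since $(S-s)^{1/2}(1+\sigma)$ is integrable, \eqref{gain} gives all these terms the Lipschitz constant $C\Gamma^{-1/4}$.

The remaining terms are quadratic. They are $b\nabla v$ and $b\nabla z$ with small coefficients $b$, the term $(g'-\bar g')v$, and the term $b'\nabla v\nabla v$ in $(\partial_s+\sigma)(b\nabla v)$. For the last one we use $\|\nabla v_1\nabla v_2\|_{3,5/2}\lesssim\|v_1\|_Y\|v_2\|_{V^3}$. By \eqref{moser}, \eqref{coef}, \eqref{g2}, \eqref{g3} and \eqref{gain}, these terms have Lipschitz constant $C(\Gamma,C_1)\mathfrak r$.

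So $v\mapsto\tilde v$ has Lipschitz constant $\mathfrak l=C\Gamma^{-1/4}+C(\Gamma,C_1)\mathfrak r$, and the same bounds give $\tn{\tilde v}\le C\mathfrak r+\mathfrak l\,\tn v$. Choose $C_1$ and $\Gamma$ large, and then $r_0$ small. The fixed point is the required solution. Since $\varpi^{-1}\in L^2(0,S)$, it satisfies $\int_0^S\|v\|_Y\le C(S_0)\mathfrak r$.
\end{proof}

\begin{lm}\label{lm:unique}
Let $X,\tilde X$ be strong solutions on $[0,t_1]$, with density factors $m,\tilde m$ close to $1$. Suppose that $X/\alpha-y$ and $\tilde X/\alpha-y$ are small in $Y$ for one continuous function $\alpha(t)>0$. Then
\[
\mathfrak d=\|X-\tilde X\|_V^2+\|X_t-\tilde X_t\|_{0,3}^2+\|m-\tilde m\|_{C^{122}}^2
\]
satisfies $\mathfrak d(t)\le C\mathfrak d(0)$, where $C$ does not depend on $\tilde X$.
\end{lm}

\begin{proof}
Subtract the equations, written in the time $t$, and test with $X_t-\tilde X_t$. In the viscous term, let the difference of the coefficients multiply $\nabla X_t$. Lemmas \ref{lm:korn}(i) and \ref{lm:grav} give
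\[
\mathfrak d'+c\|X_t-\tilde X_t\|_V^2\le C\bigl(1+\|\nabla X_t\|_\infty^2\bigr)\mathfrak d .
\]
Gr\"onwall's inequality concludes the proof.
\end{proof}

Strong solutions are continuous in $Y$, so Lemma \ref{lm:unique} and a connectedness argument show that all solutions constructed in this paper are unique.

\section{Stability of the Profile}\label{sec:apriori}

We return to the variables of Section \ref{sec:variables}, for $\eps$-admissible data. The quantities to be estimated are
\begin{gather*}
\cD_k=\|v\|_{V^k}^2+\|W\|_{k,7/2}^2,\qquad\Lambda=\|v\|_Y+\|w^{3/2}\nabla W\|_\infty,\\
\omega=\sup_\lambda\lambda^{6/5}[W]_4,\qquad h=G(v)+\omega+\|v_s\|_{V^3}.
\end{gather*}
For functions of time, put $\|\phi\|_\star^2=\int_0^S(1+s)^{3/2}\phi^2\,ds$. This norm controls the $L^1$ norm. Since $\omega\lesssim\|W\|_\infty^{1/5}\|W\|_{5,2}^{4/5}$, the norm $\|h\|_\star$ is finite for a strong solution on $[0,S]$.

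Throughout this section we assume that on $[0,S]$
\begin{equation}\label{boot}
e+\|v\|_{V^3}\le\eps_1,\qquad\|h\|_\star\le\eps_1,\qquad|H|\le\eps_1,
\end{equation}
where $\eps_1$ is small and $\eps\le\eps_1$. Constants do not depend on $S$, $\eps$ or $\eps_1$. By the definition of $W$, \eqref{g4}, \eqref{Wconstraints} and \eqref{dual},
\begin{equation}\label{easy}
|\delta|+\|W\|_\infty+\|\nabla W\|_\infty\lesssim e,\qquad\kappa+|\delta_s|\lesssim\eps_1\|v\|_V,\qquad|\delta_s|\lesssim\cD_0 .
\end{equation}
At $s=0$, the quantities $e$, $e_N$, $|H|$, $\|v\|_Y$, $\|v\|_{V^N}$, $\|W\|_{N,2}$, $[\nabla W]_3$ and $\|v_s\|_{3,3}$ are all $O(\eps)$. For the last one, \eqref{mom} gives $|Z^Iv_s(0)|\lesssim\eps w^{-3/2}$. This is why no compatibility condition is needed.

We first derive the energy inequalities, then estimate $\Lambda$ near the boundary, and finally improve \eqref{boot}.

\subsection{Energy Estimates}

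\begin{lm}\label{lm:basic}
There is a functional $\cE_0\simeq\|v\|_{0,3}^2+\|W\|_{0,2}^2$ with $\frac d{ds}\cE_0+c\cD_0\le0$. Moreover,
\begin{equation}\label{decay}
\cE_0\lesssim(1+s)^{-10/3},\qquad\int_0^S(1+s)^{13/4}\cD_0\,ds\lesssim1 .
\end{equation}
\end{lm}

\begin{proof}
By \eqref{dual}, \eqref{coef}, \eqref{g2} and \eqref{easy},
\begin{equation}\label{R0}
\|R_1\|_{V_*}+\|R_2\|_{0,1/2}\lesssim\eps_1\cD_0^{1/2}.
\end{equation}
Since $\langle W_s,1\rangle=0$ determines $c_s$, we also have $\|W_s\|_{0,1/2}\lesssim\cD_0^{1/2}$.

The identities \eqref{constraints} and \eqref{Wconstraints} give the approximate orthogonality relations
\begin{equation}\label{orth}
\Bigl|\int w^3v\cdot\zeta\Bigr|\lesssim\eps_1\|v\|_V\|\zeta\|_V\quad(\zeta\in\cK_0),\qquad
|\langle W,\Dw\zeta\rangle|\lesssim\eps_1\|W\|_{0,7/2}\|\zeta\|_V\quad(\zeta=a+a_0y).
\end{equation}
For the second relation, write $\langle W,\Dw\zeta\rangle=\int w^3\nabla W\cdot(mF^{-1}(a+a_0\eta)-\zeta)$. The last factor is $O(\eps_1)\|\zeta\|_V$ in $V$, because $|\nabla F|\lesssim\eps_1/w$.

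\emph{The potential energy.} Let $\Pi$ be the $L^2(w^2)$ projection onto $\mathcal X$, and let $\cT=(\Pi L|_{\mathcal X})^{-1}\Pi$. By Lemma \ref{lm:L}, $\cT$ is bounded and symmetric, and $\langle\cT W,W\rangle\simeq\|\Pi W\|_{0,2}^2$. The polynomial $p=W-\Pi W$ satisfies $\langle p,1\rangle=0$ and
\[
\int w^3|\nabla p|^2=\langle\Pi W-W,\Dw\nabla p\rangle .
\]
By \eqref{orth}, $\|p\|_{0,2}\lesssim\|\Pi W\|_{0,2}+\eps_1\|W\|_{0,2}$. Hence $\langle\cT W,W\rangle\simeq\|W\|_{0,2}^2$.

The identity $\frac43\cT\phi=\Pi\phi-\Pi\Delta^{-1}(w^2\cT\phi)$ shows that $\cT$ is also bounded for $\|\cdot\|_{0,1/2}$. By \eqref{orth}, $\Dw v-\Pi\Dw v$ is a polynomial of size $O(\eps_1\|v\|_V)$. Since $\cT L$ is the identity on $\mathcal X$ and $\cT1=0$, the second equation of \eqref{system} gives
\begin{equation}\label{TW}
\|\cT W_s+\Dw v\|_{0,1/2}\lesssim\eps_1\cD_0^{1/2}.
\end{equation}

\emph{The three dissipation terms.} Let $K$ be the $L^2(w^3)$ projection of $v$ onto $\cK_1$. Put $\mathfrak s=\|\Sh(\nabla v)\|_{0,5/2}$ and $\mathfrak w=\|W\|_{0,7/2}$. By Lemma \ref{lm:korn}(i) and \eqref{orth},
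\[
\|v-K\|_V\lesssim\mathfrak s+\eps_1\|v\|_V,\qquad\cD_0\simeq\mathfrak s^2+\mathfrak w^2+\|K\|_V^2 .
\]
Test the first equation of \eqref{system} with $v$ and use \eqref{TW}. The terms $\langle W,\Dw v\rangle$ cancel, and
\begin{equation}\label{c0}
\frac d{ds}\bigl(\|v\|_{0,3}^2+\langle\cT W,W\rangle\bigr)\le-\mu\,\mathfrak s^2+C\eps_1\cD_0 .
\end{equation}
Next, test it with $\cB W$. The pressure term gives $\|W-\bar W\|_{0,7/2}^2$, which controls $\mathfrak w^2$ because $\langle W,1\rangle=0$. Also, $\int w^3v\cdot\cB W_s=\int w^3(v-K)\cdot\cB W_s$. Therefore
\begin{equation}\label{c1}
-\frac d{ds}\int w^3v\cdot\cB W\le-c\,\mathfrak w^2+C\mathfrak s\,\cD_0^{1/2}+C\eps_1\cD_0 .
\end{equation}
Finally, testing with elements of $\cK_1$ gives $\|K_s\|_V\lesssim\mathfrak w+\eps_1\cD_0^{1/2}$. By \eqref{TW} and the injectivity of $\Dw$ on $\cK_1$,
\begin{equation}\label{c2}
\frac d{ds}\langle\cT W,\Dw K\rangle\le-c\|K\|_V^2+C(\mathfrak s^2+\mathfrak w^2)+C\eps_1\cD_0 .
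\end{equation}
Add \eqref{c0}, $\theta_1$ times \eqref{c1}, and $\theta_1\theta_2$ times \eqref{c2}. Choose $\theta_2$, then $\theta_1$, then $\eps_1$ small. This defines $\cE_0$ and proves the differential inequality.

\emph{Decay.} Let $0<d\le\frac14$. Compare $W$ at points of depth less than $d$ with its value a distance $d$ further inside. Since $\|\nabla W\|_\infty\lesssim1$,
\[
\|W\|_{0,2}^2\lesssim d^{-3/2}\|W\|_{0,7/2}^2+d^5 .
\]
Taking $d$ to be a small multiple of $\cE_0^{1/5}$ gives $\cD_0\gtrsim\cE_0^{13/10}$, and hence the first bound in \eqref{decay}. For the second, multiply the differential inequality by $(1+s)^{13/4}$ and integrate.
\end{proof}

\begin{lm}\label{lm:high}
There is a functional $\cE_N\simeq\|v\|_{N,3}^2+\|W\|_{N,2}^2$ with
\[
\frac d{ds}\cE_N+c\cD_N\lesssim\Lambda^2e_N^2 .
\]
\end{lm}

\begin{proof}
We claim that
\begin{equation}\label{RN}
\|R_1\|_{V_*^N}+\|R_2\|_{N,1/2}\lesssim\eps_1\cD_N^{1/2}+\Lambda e_N .
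\end{equation}
This follows from \eqref{dual}, \eqref{moser}, \eqref{coef}, \eqref{g2} and \eqref{easy} for every term except $w^3b\nabla W$, where $b=F^{-\top}-\mathbb I$. If no derivative falls on $b$, we use the second line of \eqref{dual}. Otherwise, write the term as $w^{3/2}bU$ with $U=w^{3/2}\nabla W$, and apply \eqref{moser} to the pair $(Zb,U)$ with $k=N-1$. This gives the bound
\[
\|Zb\|_\infty\|U\|_{N-1,5/2}+\|U\|_\infty\|b\|_{N,5/2}\lesssim\eps_1\|W\|_{N,7/2}+\Lambda e_N,
\]
because $w\nabla$ is a smooth combination of the fields $Z$. So \eqref{RN} holds.

Let $1\le|I|=k\le N$, $v^I=Z^Iv$ and $W^I=Z^IW$. The nonlocal part of $L$ is of lower order, by \eqref{g1} and \eqref{dual}. With \eqref{comm}, we get
\begin{gather*}
w^3v_s^I+Av^I+w^3\nabla W^I=R_1^I,\qquad W_s^I+\tfrac43\Dw v^I=R_2^I,\\
\|R_1^I\|_{V_*}+\|R_2^I\|_{0,1/2}\lesssim\cD_{k-1}^{1/2}+\eps_1\cD_N^{1/2}+\Lambda e_N .
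\end{gather*}
The projection $\Pi_\cK v^I$ is $O(\cD_{k-1}^{1/2})$. So is the mean $\overline{W^I}$, after one integration by parts. Test with $v^I$ and $\cB W^I$, as in \eqref{c0} and \eqref{c1}. For small $\theta_3$, the functional
\[
E_I=\|v^I\|_{0,3}^2+\tfrac34\|W^I\|_{0,2}^2-\theta_3\int w^3v^I\cdot\cB W^I
\]
satisfies
\[
\frac d{ds}E_I+c\bigl(\|v^I\|_V^2+\|W^I\|_{0,7/2}^2\bigr)\lesssim\cD_{k-1}+\eps_1^2\cD_N+\Lambda^2e_N^2 .
\]
Take $\cE_N=\cE_0+\sum_I\theta_4^{|I|}E_I$ with $\theta_4$ small, and then decrease $\eps_1$.
\end{proof}

\begin{lm}\label{lm:time}
We have
\[
\sup_s\|v_s\|_{3,3}^2+\bigl\|\,\|v_s\|_{V^3}\bigr\|_\star^2\lesssim\eps^2+\int_0^S(1+s)^{3/2}\bigl(\cD_0+G(v)^2+\Lambda^2\|v\|_{V^3}^2\bigr)ds .
\]
\end{lm}

\begin{proof}
Differentiating \eqref{lag} in $s$ gives $w^3v_{ss}+Av_s=R_3$, where
\[
R_3=\partial_s\bigl(\mathfrak f+w^3f-w^3(\tfrac12Hv+(\delta+\kappa)\eta)\bigr).
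\]
We use the algebra property of $[\cdot]_3$, together with \eqref{g4}, \eqref{easy}, $|H_s|\lesssim1$ and $|\kappa_s|\lesssim\eps_1\|v_s\|_V$. They give
\[
\|R_3\|_{V_*^3}\lesssim\eps_1\|v_s\|_{V^3}+\Lambda\|v\|_{V^3}+G(v).
\]
By \eqref{system} and \eqref{R0},
\[
\|v_s\|_{0,3}^2\le\|w^3v_s\|_{V_*}\|v_s\|_V\lesssim\cD_0^{1/2}\|v_s\|_V,
\]
which controls $\Pi_\cK v_s$. Apply $\tilde Z^I$ with $|I|\le3$, test with $Z^Iv_s$, and sum with small weights as before. We obtain a functional $\cE_*\simeq\|v_s\|_{3,3}^2$ with
\[
\frac d{ds}\cE_*+c\|v_s\|_{V^3}^2\lesssim\cD_0+G(v)^2+\Lambda^2\|v\|_{V^3}^2 .
\]
Multiply by $(C+s)^{3/2}$, with $C$ large, and integrate.
\end{proof}

\subsection{Boundary Estimates}

\begin{lm}\label{lm:boundary}
Let $\mathfrak h=\eps+\|h\|_\star$. There is a function $\tilde h$ with $\|\tilde h\|_\star\lesssim\mathfrak h$ such that
\begin{equation}\label{Lambda}
\Lambda(s)\lesssim\frac{\mathfrak h}{1+s}+\tilde h(s),\qquad e(s)\lesssim\mathfrak h .
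\end{equation}
\end{lm}

\begin{proof}
On the inner ball $B^1$ we have $[\nabla v]_3+|\nabla W|\lesssim h$. So let $\lambda\le\frac12$. In this proof, $O(\phi)$ denotes a function whose norm $[\cdot]_3$ is at most $C\phi$. Define
\[
P=\cI\bigl(\bar\rho F^{-\top}\nabla W\bigr),\qquad P_\nu=\nu\cdot P .
\]
Since $\partial_r(w^{5/2}P)=\bar\rho F^{-\top}\nabla W$, we have $|w^{3/2}\nabla W|\lesssim[P]_3$ on $B^\lambda$.

\emph{Step 1: $P$ controls $\nabla v$.} By \eqref{mom} and Lemma \ref{lm:I},
\[
\Sigma\nu=P+\cI\Bigl(\bar\rho\bigl(v_s+\tfrac12Hv+\kappa\eta\bigr)-w^{5/2}\dv^\tau\Sigma\Bigr).
\]
We have $[w^3v_s]_3\lesssim\lambda^{9/4}\|v_s\|_{V^3}$ by \eqref{hardy}, and $[w^{5/2}\dv^\tau\Sigma]_3\lesssim\lambda^{13/8}G(v)$ by \eqref{coef}. Both exponents exceed $\frac32$, and the other terms are $O(\lambda^3G(v))$. Hence $\Sigma\nu=P+O(h)$. Since $\nabla^\tau v=O(h)$, \eqref{normal} gives
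\begin{equation}\label{traction}
\mu\bigl(\partial_rv+\tfrac13(\nu\cdot\partial_rv)\nu\bigr)=P+O\bigl(\eps_1[\nabla v]_3+h\bigr).
\end{equation}
In particular, $[\nabla v]_3\lesssim[P]_3+h$.

\emph{Step 2: the tangential part of $P$.} Let $n=JF^{-\top}\nu$. If $(\tau_1,\tau_2,\nu)$ is an oriented orthonormal frame, then $n=F\tau_1\times F\tau_2$ and $\partial_r(F\tau_i)=(\tau_i\cdot\nabla F)\nu$. So $\partial_rn$ contains only angular derivatives of $F$, and $[\partial_rn]_3\lesssim\lambda^{-7/24}$ by \eqref{interp}. Since $n\times F^{-\top}\nu=0$,
\[
n\times P=\cI\bigl(w^{5/2}\,\partial_rn\times P+\bar\rho\,n\times F^{-\top}\nabla^\tau W\bigr).
\]
We have $[w^3\nabla W]_3\lesssim\lambda^{4/5}\omega$, so $[P]_3\lesssim\lambda^{-7/10}\omega$. The two integrands are therefore $O(\lambda^{5/2-7/24-7/10}\omega)$ and $O(\lambda^{9/5}\omega)$. Again both exponents exceed $\frac32$, so $n\times P=O(\omega)$. As $n-\nu=O(\eps_1)$, we conclude that
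\begin{equation}\label{reduce}
[\nabla v]_3+[P]_3\lesssim[P_\nu]_3+h .
\end{equation}

\emph{Step 3: relaxation of $P_\nu$.} By \eqref{force},
\[
P=w^{3/2}Q\nu+\cI\bigl(w^4\dv^\tau Q+\bar\rho(g+\delta\eta)\bigr).
\]
The time derivative of the integrand is $O(\lambda^3G(v))$, by \eqref{coef}, \eqref{g4} and \eqref{easy}. Next, $Q_s=-\frac13(\dv v)\mathbb I-\nabla v^\top+b\nabla v$ with a small coefficient $b$. Thus
\[
\partial_sP_\nu=w^{3/2}\Bigl(-\tfrac43\,\nu\cdot\partial_rv+O\bigl(\eps_1[\nabla v]_3+h\bigr)\Bigr).
\]
By \eqref{traction} and \eqref{reduce}, this is
\[
\partial_sP_\nu+\mu^{-1}w^{3/2}P_\nu=w^{3/2}\,O\bigl(\eps_1[P_\nu]_3+h\bigr).
\]
Put $\gamma=\lambda^{3/2}$. There is $c_0>0$ such that multiplication by $e^{-sw^{3/2}/\mu}$ has norm $\lesssim e^{-2c_0\gamma s}$ for $[\cdot]_3$. Also, $[P_\nu(0)]_3\lesssim\eps\gamma$ by Lemma \ref{lm:I}. For small $\eps_1$, Duhamel's formula and Gr\"onwall's inequality give
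\begin{equation}\label{duhamel}
[P_\nu(s)]_3\lesssim\eps\gamma e^{-c_0\gamma s}+\int_0^s\gamma e^{-c_0\gamma(s-s')}h(s')\,ds' .
\end{equation}

Integrate \eqref{duhamel} in $s$, for fixed $\lambda$. With \eqref{reduce}, this gives $\int_0^S[\nabla v]_3\,ds\lesssim\mathfrak h$, uniformly in $\lambda$. Since also $\|v\|_{V^9}\le h$, we obtain $e\lesssim\mathfrak h$.

Now take the supremum over $\lambda$ in \eqref{duhamel}. The first term and the part $s'<s/2$ of the integral are $\lesssim\mathfrak h/(1+s)$. The rest is at most a constant times $(1+s)^{-3/4}$ times the Hardy--Littlewood maximal function of $(1+s)^{3/4}h\,\mathbf 1_{[0,S]}$. The maximal theorem in $L^2$ completes the proof.
\end{proof}

\subsection{Pointwise Bounds}

\begin{prop}\label{prop:close}
If $\eps_1$ is small enough, then \eqref{boot} implies
\[
\sup_{[0,S]}\bigl(e+\|v\|_{V^3}+\|v_s\|_{3,3}+|\delta|+\kappa\bigr)+\|h\|_\star+\|\Lambda\|_{L^2(0,S)}\lesssim\eps^{1/40}.
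\]
\end{prop}

\begin{proof}
We have $e_N(s)\lesssim\eps+\int_0^s\cD_N^{1/2}$. Use Hardy's inequality in time for the first term of \eqref{Lambda}, and the Cauchy--Schwarz inequality for the second. This gives
\[
\int_0^S\Lambda^2e_N^2\,ds\lesssim\mathfrak h^2\Bigl(\eps^2+\int_0^S\cD_N\,ds\Bigr).
\]
Since $\mathfrak h\le2\eps_1$, the last term can be absorbed in Lemma \ref{lm:high}. Hence
\begin{equation}\label{top}
\sup_s\cE_N+\int_0^S\cD_N\,ds\lesssim\eps^2 .
\end{equation}

Next, $\|v\|_{V^9}\lesssim\|v\|_V^{37/40}\|v\|_{V^N}^{3/40}$, and $\frac{37}{40}\cdot\frac{13}4>3$. So \eqref{decay} and \eqref{top} give $\int(1+s)^3\|v\|_{V^9}^2\lesssim\eps^{3/20}$. By \eqref{Lambda} and H\"older's inequality,
\[
\|G(v)\|_\star^2\le\Bigl(\int(1+s)^{3/4}\Lambda^2\Bigr)^{2/3}\Bigl(\int(1+s)^3\|v\|_{V^9}^2\Bigr)^{1/3}\lesssim\eps^{1/20}.
\]

For $\omega$, we use $[W]_0\lesssim\min\{1,\lambda^{-3/2}(1+s)^{-5/3}\}$ and $[W]_N\lesssim\lambda^{-3/2}\eps$. They give
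\[
[W]_4\lesssim[W]_0^{29/30}[W]_N^{1/30}\lesssim\bigl(\lambda^{-3/2}(1+s)^{-5/3}\bigr)^{23/30}\bigl(\lambda^{-3/2}\eps\bigr)^{1/30}.
\]
Thus $\omega\lesssim\eps^{1/30}(1+s)^{-23/18}$, and $\|\omega\|_\star\lesssim\eps^{1/30}$.

By \eqref{boot} and \eqref{top},
\[
\sup_s\|v\|_{V^3}^2\lesssim\eps^2+\|v\|_{L^2V^3}\|v_s\|_{L^2V^3}\lesssim\eps .
\]
With \eqref{Lambda} and \eqref{top}, this gives $\int(1+s)^{3/2}\Lambda^2\|v\|_{V^3}^2\lesssim\eps$. Interpolating between \eqref{decay} and \eqref{top} gives $\int(1+s)^{3/2}\cD_0\lesssim\eps$. So the right side in Lemma \ref{lm:time} is $\lesssim\eps^{1/20}$. We have shown that $\mathfrak h\lesssim\eps^{1/40}$. The remaining bounds follow from \eqref{Lambda} and \eqref{easy}.
\end{proof}

\section{Collapse, Expansion and Asymptotic Stability}

\subsection{The limiting profile}

\begin{lm}\label{lm:profile}
Consider pairs $(q,\delta)$, where $q\ge0$ is continuous and supported in $\{|x|\le2\}$, such that
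\begin{equation}\label{steady}
4q+\Delta^{-1}q^3+\tfrac12\delta|x|^2=c\ \text{ on }\{q>0\},\qquad\int q^3x=0,\qquad\int q^3|x|^2=I_*
\end{equation}
for some constant $c$. If $\|q-w\|_\infty+|\delta|$ is small enough, then the pair is determined by $M=\int q^3$, the function $q$ is radial, and $\delta$ has the sign of $M_*-M$.
\end{lm}

\begin{proof}
On $\{|x|\le3\}$, the function $\phi=\frac14(c-\Delta^{-1}q^3-\frac12\delta|x|^2)$ is $C^1$-close to the corresponding function for $(w,0)$. The latter is radially decreasing, with a simple zero at $r=1$. So $\{\phi>0\}$ is connected in this ball. The set $\{q>0\}$ is open and relatively closed in it, and therefore $q=\phi_+$.

Take two sequences of pairs $(q_j,\delta_j)\neq(\tilde q_j,\tilde\delta_j)$, both converging to $(w,0)$. Divide the differences of $\phi$, $\delta$ and $M$ by $\|\phi_j-\tilde\phi_j\|_\infty+|\delta_j-\tilde\delta_j|$. By compactness of $\Delta^{-1}$, a subsequence converges uniformly to a limit $(\hat\phi,\hat\delta,\hat M)$ with $(\hat\phi,\hat\delta)\ne0$. It satisfies
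\[
3L\hat\phi=\hat c-\tfrac12\hat\delta|x|^2\ \text{ on }\{|x|\le3\},\qquad
\langle\hat\phi,y_i\rangle=\langle\hat\phi,|y|^2\rangle=0,\qquad3\langle\hat\phi,1\rangle=\hat M .
\]
Pairing with $\Dw y$ and using Lemma \ref{lm:L}, we get $I_*\hat\delta=4w'(1)\hat M$. Suppose that $\hat M=0$. Then $\hat\delta=0$, $\hat\phi\in\mathcal X$ and $\langle L\hat\phi,\hat\phi\rangle=0$. So $\hat\phi=0$ on $B$, hence $\hat c=0$ and $\hat\phi=0$ everywhere, a contradiction.

It follows that distinct pairs near $(w,0)$ have distinct masses, and that $(\delta-\tilde\delta)/(M-\tilde M)$ is close to $4w'(1)/I_*<0$. This proves uniqueness and the statement on the sign. Uniqueness and rotation invariance give radial symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix $\eps_1$ as in Section \ref{sec:apriori}, and small compared with $r_0(1)$. Then take $\eps$ small in terms of $\eps_1$. By Proposition \ref{prop:local} with $\sigma=0$ and $S=1$, the solution exists for $0\le s\le\frac14$, and \eqref{boot} holds strictly for small $S$.

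\emph{Continuation.} Suppose that \eqref{boot} holds up to some time. By Proposition \ref{prop:close}, its first two inequalities hold with $\eps_1/2$ in place of $\eps_1$. By \eqref{Heq},
\begin{equation}\label{Hmonotone}
\eps_1^2/16\le H_s\le\eps_1^2\qquad\text{whenever }\eps_1/2\le|H|\le\eps_1 .
\end{equation}
In particular $H$ never reaches $-\eps_1$.

Call $s_0$ a \emph{good time} if $v(s_0)\in V^N$ and $\|v(s_0)\|_Y\le C\eps^{1/40}$. By Proposition \ref{prop:close}, for suitable $C$ every interval of length $\frac18$ contains a good time. At such a time, rescale the solution by the constant $\alpha(s_0)$. Its position, velocity and acceleration become
\[
\eta,\qquad v+H\eta,\qquad z_0=v_s+\tfrac12Hv+(\delta+\kappa)\eta,
\]
and $\|z_0\|_{3,3}\lesssim\eps^{1/40}$. So Proposition \ref{prop:local} applies with $\sigma=0$, $S=1$ and $\mathfrak r\lesssim\eps_1$. It continues the solution up to $s_0+\frac14$ at least. Consequently, either $H$ reaches $\eps_1$ at a finite $s$, or \eqref{boot} holds for all $S<\infty$ with $|H|<\eps_1$.

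\emph{First alternative: $H$ reaches $\eps_1$.} By \eqref{Hmonotone}, there is a good time with $H\in[\eps_1/2,\eps_1]$. From then on, replace $\alpha(t)$ by its tangent line at that time. This leaves $\eta$ and $v$ unchanged at that time. The equation becomes \eqref{local} with $\sigma=(S-s)^{-1}$, $S=2/H\le4/\eps_1$, and the same $z_0$. Now $\mathfrak r\lesssim\eps^{1/40}$, which is less than $r_0(4/\eps_1)$ for small $\eps$. By Proposition \ref{prop:local}, the solution exists for all $t$, and $\eta$ converges in $Y$ to a map close to the identity. This is case (c).

\emph{Second alternative: the profile converges.} By \eqref{easy} and Lemma \ref{lm:basic}, $\delta$ has a limit $\delta_\infty$, and
\begin{equation}\label{dconv}
|\delta(s')-\delta(s)|+\kappa(s')\le C_0\,\cE_0(s)\lesssim(1+s)^{-10/3}\qquad(s'\ge s).
\end{equation}
The profile satisfies $q\circ\eta=w\,m^{1/3}J^{-1/3}$. Since $w\nabla F$ is bounded, $q$ is uniformly Lipschitz on $\mathbb R^3$. By \eqref{interp},
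\[
\|\eta_s\|_\infty+\|\partial_s(q\circ\eta)\|_\infty\lesssim G(v),\qquad\int_s^\infty G(v)\,ds'\lesssim(1+s)^{-1/4}.
\]
So $\eta$ and $q$ converge uniformly, at the rate $(1+s)^{-1/4}$. The limit $\eta_\infty$ is bi-Lipschitz, and $\{q_\infty>0\}=\eta_\infty(B)$. Since $W\to0$, the pair $(q_\infty,\delta_\infty)$ satisfies \eqref{steady}. By Lemma \ref{lm:profile}, it equals $(w_M,\delta_M)$.

\emph{The radius.} Let $\beta=\alpha^{-1/2}$. By \eqref{Heq} and \eqref{dconv},
\[
\beta_{ss}=-\tfrac12(\delta+\kappa)\beta=\bigl(-\tfrac12\delta_M+O((1+s)^{-10/3})\bigr)\beta,\qquad\frac{dt}{ds}=\beta^{-3}.
\]
The error is integrable against $s\,ds$. So $\beta$ and $\beta_s$ behave as for the equation without the error \cite[Ch.~XI, \S9]{Hartman}. If $\delta_M>0$, then $\beta$ changes sign, which is impossible.

Suppose that $\delta_M<0$, that is, $M>M_*$. Put $b_M=\sqrt{2|\delta_M|}$. Then $\beta\sim ce^{\pm b_Ms/2}$ with $c>0$, and $H\to\mp b_M$. For the upper sign, $T<\infty$ and $T-t\sim\frac2{3b_M}\alpha^{3/2}$. This is case (a), and the stated rates follow because $s$ is comparable to $|\log(T-t)|$. For the lower sign, $T=\infty$ and $t\sim\frac2{3b_M}\alpha^{3/2}$. This is case (b).

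Suppose that $\delta_M=0$, that is, $M=M_*$. Then either $\beta\to c>0$ and $\beta_s\to0$, or $\beta_s\to c>0$. In the latter case $T-t\sim(2c^3s^2)^{-1}$, so $\alpha\sim2c(T-t)$. This is case (d). The four cases exclude one another. \qed

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}

If $M<M_*$, only case (c) is possible. For the collapse criterion we use the formula for $E$ in \eqref{Heq}. In case (c), $E>0$ at the time when $H=\eps_1$, so $E(0)>0$. In case (b), $E\to0$. In case (d),
\[
E=I_*\bigl(2\beta_s^2+O(\beta^2(1+s)^{-10/3})\bigr)
\]
has a nonnegative limit. Under either energy hypothesis of Theorem \ref{thm2}, \eqref{energy} shows that $E(0)\le0$ and that $E$ is bounded above by a negative constant after a positive time. This leaves only case (a), and proves Theorem \ref{thm2}.

For Theorem \ref{thm3}, fix a solution and a time $t_1<T$. We have shown that every admissible solution keeps $X/\alpha-y$ small in $Y$, and that it can end in finite time only if $\alpha\to0$. By Lemma \ref{lm:unique} and a continuity argument, solutions with nearby admissible data exist on $[0,t_1]$. On this interval, $\alpha$, $H$, $\delta$ and $\cE_0$ depend continuously on the data, uniformly in time.

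Suppose that the given solution is in case (a). Choose $t_1$ so late that $H<0$ and $\delta+C_0\cE_0<0$ at $t_1$. Nearby solutions satisfy the same inequalities, and have $|H|<\eps_1$ on $[0,t_1]$. By \eqref{dconv}, which is valid as long as \eqref{boot} holds, their $\delta+\kappa$ stays below a negative constant afterwards. By \eqref{Heq}, $H$ then cannot reach $0$. So the second alternative holds, with $\delta_M<0$ and $H<0$ for $t\ge t_1$. This is case (a).

Suppose that the given solution is in case (c). Choose $t_1$ to be the first time at which $H=\eps_1$. Nearby solutions have $H\ge\eps_1/2$ at $t_1$. By \eqref{Hmonotone}, they reach $H=\eps_1$, before or after $t_1$, and so they are in case (c). \qed

\end{document}
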